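\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amscd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{remn}{Remark}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\BS}{\mathbb{S}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\OH}{\operatorname{H}}
\newcommand{\SL}{\operatorname{SL}}
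\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\ratmap}{\dashrightarrow}

\begin{document}

\title[Zariski dense orbits on non-uniruled varieties]
{Zariski dense orbits on hyperk\"ahler manifolds and other non-uniruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A cohomologically hyperbolic automorphism of a non-uniruled projective
variety has a Zariski dense orbit over any algebraically closed field of
characteristic zero, including $\overline{\QQ}$. We deduce the Zariski
dense orbit conjecture for surjective endomorphisms of projective
hyperk\"ahler manifolds of any dimension, and the potential density of
rational points on those with an automorphism of positive entropy.
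\end{abstract}

\maketitle

\section{Introduction}

The ground field $\kk$ is algebraically closed of characteristic zero.
The \emph{Zariski dense orbit conjecture}, due to Medvedev--Scanlon
\cite{MS} and Amerik--Bogomolov--Rovinsky \cite{ABR} after Zhang
\cite{Zh}, predicts that a dominant rational self-map $f$ of a variety
$X$ satisfies one of the following:
\begin{enumerate}
\item[(a)] $f$ preserves a non-constant rational function.
\item[(b)] Some point of $X(\kk)$ has a well-defined and Zariski dense
forward orbit.
\end{enumerate}
For uncountable $\kk$ one can use a very general point \cite{AC}. The
difficult case is $\kk=\overline{\QQ}$, where countably many invariant
subvarieties could cover all the points. The conjecture is known for
abelian varieties \cite{GS} and for endomorphisms of smooth projective
surfaces \cite{Xi1}. Following Matsuzawa--Wang \cite{MW}, Matsuzawa--Xie
\cite{MX} proved it over $\overline{\QQ}$ for birational maps whose
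dynamical degrees satisfy $\lambda_3<\lambda_1$. In this paper we treat
a class of automorphisms with no restriction on the dimension.

\subsection{Hyperk\"ahler manifolds}

A \emph{hyperk\"ahler manifold} means here a simply connected smooth
projective variety whose space of $2$-forms is spanned by a symplectic
form.

\begin{thmA}
The Zariski dense orbit conjecture holds for every surjective
endomorphism $f$ of a hyperk\"ahler manifold $X$ over $\kk$. More
precisely, \emph{(b)} holds if $\lambda_1(f)>1$, and \emph{(a)} holds if
$\lambda_1(f)=1$.
\end{thmA}

\begin{remn}
\begin{enumerate}
\item By Oguiso \cite{Og1}, $\lambda_i=\lambda_1^{\min(i,n-i)}$ for
$n=\dim X$. So the condition $\lambda_3<\lambda_1$ fails whenever
$n\geq4$.
\item The new part is the case $\lambda_1>1$. The other case follows
quickly from the recently proved SYZ conjecture \cite{EM}, \cite{OAI},
which is used nowhere else in this paper.
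\end{enumerate}
\end{remn}

\subsection{Non-uniruled varieties}

An automorphism of an $n$-dimensional projective variety is
\emph{cohomologically hyperbolic} if one of its dynamical degrees
$\lambda_0,\dots,\lambda_n$ is larger than all the others. Our main
result is the following.

\begin{thmB}
Let $f$ be a cohomologically hyperbolic automorphism of a non-uniruled
projective variety $X$ over $\kk$. Then some point of $X(\kk)$ has a
Zariski dense forward orbit.
\end{thmB}

Theorem~B applies in particular to Calabi--Yau manifolds. No conjecture
of the minimal model theory is assumed. We do not treat uniruled
varieties, or birational maps having no biregular model.

\subsection{Rational points}

Rational points are expected to be potentially dense on all projective
manifolds with trivial canonical class. Bogomolov--Tschinkel \cite{BT}
proved this for K3 surfaces with an infinite automorphism group. For
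positive entropy, we extend their result to every dimension.

\begin{thmC}
Let $X$ be a projective variety over a number field $K$. Suppose that
$X_{\overline K}$ is a hyperk\"ahler manifold with an automorphism of
positive entropy or, more generally, a non-uniruled variety with a
cohomologically hyperbolic automorphism. Then $X(K')$ is Zariski dense
for some finite extension $K'/K$.
\end{thmC}

\begin{remn}
Potential density on hyperk\"ahler manifolds has been studied for
fourfolds in \cite{AVo}, \cite{ABR}, \cite{HK4}, and in the presence of a
Lagrangian fibration in \cite{Gg}. Theorem~C covers, for example, every
hyperk\"ahler manifold of Picard number two whose nef cone has irrational
boundary (cf.\ \cite{Og2}); such a manifold has no Lagrangian fibration.
Automorphisms of positive entropy occur in every deformation class with
$b_2\geq5$ \cite{AVe}.
\end{remn}

\subsection{The method}

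In \cite{ABR}, a dense orbit is found by $p$-adic linearization at a
fixed point with multiplicatively independent multipliers. No such point
exists when a volume form is preserved. In the symplectic case, the best
local information one can expect is that an orbit closure contains a
Lagrangian torus.

We first reduce to singular Calabi--Yau and irreducible symplectic
varieties. On these we prove, by an auxiliary polynomial, that some
periodic point has a non-degenerate Birkhoff normal form; this is an
algebraic statement in the spirit of Liv\v{s}ic's theorem. A $p$-adic
version of the Kolmogorov--Arnold--Moser iteration then gives invariant
tori near that point. If a Lagrangian torus so obtained is not Zariski
dense, then an integral combination of its action variables is a
$p$-adic period of the symplectic form. We exclude this by choosing the
valuations of the action variables. The idea of avoiding countably many
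algebraic loci by means of $p$-adic periods is due, in a different
setting, to Maulik--Poonen \cite{MP}.

\subsection*{Organization of the paper}
The reduction is carried out in Section~\ref{sect:blocks}. The periodic
point is found in Section~\ref{sect:jets}. Section~\ref{sect:tori}
treats the invariant tori and the periods, and the three theorems are
proved in Section~\ref{sect:proof}. Appendix~\ref{append:deg} contains an
estimate of degrees needed in Section~\ref{sect:jets}.

\subsection*{Notation and terminology}
Varieties are irreducible. We say \emph{hyperbolic} for cohomologically
hyperbolic, and \emph{dense orbit} for Zariski dense forward orbit. The
letter $f$ also denotes the maps induced by $f$, and \emph{periodic}
means invariant under a power of $f$. A dense orbit remains dense when
$f$ is replaced with a power, and it avoids every proper periodic closed
subset. A \emph{pseudo-automorphism} is a birational self-map which is an
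isomorphism in codimension one.

It suffices to prove the theorems when $\kk$ is the algebraic closure of
a finitely generated field. We assume this, and fix an embedding
$\kk\subset\CC$.

\section{Reduction to blocks}\label{sect:blocks}

\subsection{Invariant divisor classes}

\begin{fact}[Xie {\cite{Xi2}}]\label{fact:xie}
An automorphism $f$ of a projective variety is hyperbolic if and only if
$f^*B-B$ is big for some $\RR$-divisor class $B$. This property passes to
powers of $f$ and to images under equivariant surjective morphisms.
\end{fact}

By pulling back $B$, it also passes to equivariant generically finite
covers. If $f^*B-B$ is the sum of an ample class and an effective divisor
$E$, then it passes to invariant subvarieties not contained in $E$.

\begin{rem}\label{rem:models}
Our constructions stay within automorphisms of projective varieties.
Indeed, resolutions can be chosen equivariant, equivariant rational maps
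are resolved by their graphs, and equivariant finite extensions of the
function field are realized by normalization. If $f$ preserves a rational
fibration $X\ratmap Y$ with irreducible general fiber, then $f$ acts
biregularly on the closure of the image of $Y$ in the Chow variety of $X$
(cf.\ \cite[Lemma 5.2]{NZ}). The existence of a dense orbit is unaffected
by equivariant generically finite dominant rational maps.
\end{rem}

The next proof uses the Hodge index theorem in the manner of Dinh--Sibony
\cite{DS} (cf.\ \cite[Appendix A]{NZ}).

\begin{lem}\label{lem:movable}
Let $f$ be a hyperbolic automorphism of a smooth projective variety $X$.
If a class $P$ in the closed movable cone satisfies $f^*P\equiv P$, then
$P\equiv0$.
\end{lem}

\begin{proof}
Let $n=\dim X$. Call a non-zero symmetric $d$-linear form $\Theta$ on
$N^1(X)_\RR$ \emph{positive} if it is a limit of forms
\[ (x_1,\dots,x_d)\mapsto c\,h_1\cdots h_{n-d}\,x_1\cdots x_d \]
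with $c>0$ and $h_i$ ample. Such a form takes positive values on ample
classes. We write $\Theta x$ for its contraction with $x$. We show by
induction on $d\geq1$ that $\Theta P=0$ for every positive $\Theta$ which
is an eigenvector of $f^*$. The case $d=n$ gives $Ph^{n-1}=0$ for ample
$h$, hence the lemma.

The formula $\varphi(\Theta x)=\Theta f^*x$ defines an automorphism
$\varphi$ of the space $\Theta\cdot N^1(X)_\RR$. The closures of the
images of the ample cone and the big cone are $\varphi$-invariant cones
with non-empty interior. They contain no line, since their elements are
non-negative on ample classes. Suppose that all the eigenvalues of
$\varphi$ have modulus one. The Perron--Frobenius theorem for cones gives
a non-zero invariant linear form which is non-negative on the second
cone. It is positive on the images of big classes, but vanishes on
$\Theta(f^*B-B)$. This is absurd.

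If $d=1$, it follows that the scalar $\varphi$ is not $1$, so
$\Theta P=0$. Let $d\geq2$. Applying the Perron--Frobenius theorem to
$\varphi$ or $\varphi^{-1}$, we find an eigenvector $\Theta'=\Theta D$ in
the first cone with eigenvalue different from $1$. It is a positive form,
so $\Theta'P=0$ by induction. For ample $h_i$, the bilinear form
$q(x,y)=\Theta(x,y,h_1,\dots,h_{d-2})$ has exactly one positive
eigenvalue. We have $q(D,D)\geq0$ and $q(D,P)=0$, and $q(P,P)\geq0$ since
$P$ is movable. Moreover $D\notin\operatorname{Ker}q$. Thus $P$ is a
multiple of $D$ modulo $\operatorname{Ker}q$. Consequently the function
\[ \Theta(P,h_1,\dots,h_{d-1})/\Theta(D,h_1,\dots,h_{d-1}) \]
of ample classes does not depend on $h_{d-1}$. Being symmetric, it is
constant. So $\Theta P$ is a multiple of $\Theta'$. Since it is fixed by
$\varphi$, it is zero.
\end{proof}

We use Nakayama's decomposition $D\equiv P_\sigma(D)+N_\sigma(D)$ of a
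pseudo-effective class \cite[Chapter III]{Na}. Here $P_\sigma(D)$ lies in
the closed movable cone. The effective $\RR$-divisor $N_\sigma(D)$
depends only on the class, and is contained in every effective divisor of
that class.

\begin{cor}\label{cor:rigid}
In the situation of \emph{Lemma~\ref{lem:movable}}, the following hold.
\begin{enumerate}
\item An invariant pseudo-effective class $D$ satisfies
$D\equiv N_\sigma(D)$, and the components of $N_\sigma(D)$ are periodic.
\item The periodic prime divisors are numerically linearly independent.
In particular, they are finite in number.
\item An equivariant rational map from $X$ to a projective space with a
linear action is constant. In particular, $\CC(X)^f=\CC$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), apply the lemma to $P_\sigma(D)$. For (2), let $D_1\equiv D_2$
be effective periodic $\RR$-divisors without common components. Then
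$N_\sigma(D_1)=0$, so $D_1=D_2=0$ by (1) for a power of $f$. For (3),
apply the lemma to the linear system defining the map.
\end{proof}

\subsection{Blocks}

Let $Y$ be a projective variety of dimension $n\geq2$ with canonical
singularities and $K_Y\sim0$. Suppose that, on $Y$ and on all its
quasi-\'etale covers, the algebra of reflexive differential forms is
generated by one form $\sigma$ coming from $Y$. We say that $Y$ is
\emph{of type} $\Sp$ if $\sigma$ is a symplectic form, and \emph{of type}
$\SL$ if $n\geq3$ and $\sigma$ is a volume form. These are the
irreducible symplectic and the Calabi--Yau varieties of \cite{GGK}.

\begin{fact}\label{fact:CY}\hfill
\begin{enumerate}
\item (\cite{Dr}, \cite{Go}) Let $(X,\Delta)$ be a projective
$\QQ$-factorial klt pair such that $K_X+\Delta$ is pseudo-effective and
$P_\sigma(K_X+\Delta)\equiv0$. Then there is a birational contraction to
a klt pair $(X',\Delta')$ with $K_{X'}+\Delta'\equiv0$ which contracts
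exactly the components of $N_\sigma(K_X+\Delta)$.
\item (\cite{HP}) A projective klt variety with $K\equiv0$ has a
quasi-\'etale cover which is the product of an abelian variety and
varieties of type $\Sp$ or $\SL$.
\item (\cite[Theorem A, Proposition F]{GGK}) Let $Y$ be of type $\Sp$ or
$\SL$. The value at $y$ of any holomorphic tensor on $Y_{\mathrm{reg}}$
is fixed by all linear automorphisms of $T_yY$ preserving $\sigma_y$.
\item (\cite[Corollary 1.16]{GKP}) A projective klt variety whose smooth
locus has flat tangent bundle is a quasi-\'etale quotient of an abelian
variety. So it is not of type $\Sp$ or $\SL$.
\end{enumerate}
\end{fact}

\begin{dfn}
A \emph{block} is a smooth projective variety $X$ with a hyperbolic
automorphism $f$, birational to a variety $Y$ of type $\Sp$ or $\SL$,
such that $f^*\sigma=\sigma$ and $f$ induces a pseudo-automorphism of $Y$
without periodic prime divisors.
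\end{dfn}

On a block, $K_X$ is effective, $\sigma$ is regular, and there is no
non-zero $1$-form. The $2$-forms are the multiples of $\sigma$ in type
$\Sp$, and vanish in type $\SL$. For earlier splitting results related to
the following one, see \cite[Theorem B]{NZ} and \cite{Me}.

\begin{prop}\label{prop:split}
Let $f$ be a hyperbolic automorphism of a non-uniruled projective variety
$X$. After replacing $f$ with a power, there is an equivariant
generically finite dominant rational map
\[ A\times X_1\times\dots\times X_t\ratmap X, \]
where $f$ acts factor by factor, the $X_i$ are blocks, and $A$ is a
point or an abelian variety on which $f$ is hyperbolic.
\end{prop}

\begin{proof}
We may assume that $X$ is smooth. Then $K_X$ is pseudo-effective
\cite{BDPP}. Let $E$ be the sum of the periodic prime divisors. By
Corollary~\ref{cor:rigid}, for a small rational $\varepsilon>0$ the class
$K_X+\varepsilon E$ equals its negative part, whose support is $E$.
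Fact~\ref{fact:CY}~(1) gives a contraction $X\ratmap X'$ of exactly $E$,
with $X'$ klt and $K_{X'}\equiv0$. As $X'$ is isomorphic to
$X\setminus E$ in codimension one, $f$ is a pseudo-automorphism of $X'$
without periodic prime divisors.

Let $X''=A\times\prod Y_i\to X'$ be a cover as in
Fact~\ref{fact:CY}~(2). The group $\pi_1(X'_{\mathrm{reg}})$ has finitely
many subgroups of given index. So a power of $f$ lifts to a
pseudo-automorphism of $X''$, again without periodic prime divisors. By
Fact~\ref{fact:CY}~(3) and the K\"unneth formula, the endomorphism
algebra of the tangent sheaf of $X''$ is
$\End(\operatorname{Lie}A)\times\CC^t$. Its minimal central idempotents
give the tangent sheaves of the factors. They are defined over $\kk$, as
is the cover, and $f$ permutes them. Hence the decomposition is defined
over $\kk$, and a power of $f$ is a product of birational maps of the
factors. These are pseudo-automorphisms without periodic prime divisors.

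By Remark~\ref{rem:models} and Fact~\ref{fact:xie}, $f$ is a hyperbolic
automorphism of $A$ and of a smooth model $X_i$ of each $Y_i$. Finally,
$f$ multiplies the volume form of $X_i$ by a root of unity
\cite[Theorem 14.10]{Ue}, so a power of $f$ preserves each $\sigma$.
\end{proof}

\section{Jets at periodic points}\label{sect:jets}

In this section, $X$ is a block of dimension $n$. On the vector space $V$
with coordinates $z_1,\dots,z_n$, we use the following notation.
\begin{itemize}
\item Type $\Sp$: $n=2m$, $H=\Sp(V)$, $d=2$, $I=(I_1,\dots,I_m)$ with
$I_j=z_jz_{m+j}$, and $\sigma_0=\sum_j dI_j\wedge dz_j/z_j$.
\item Type $\SL$: $n=m+1$, $H=\SL(V)$, $d=n$, $I=I_1=z_1\cdots z_n$, and
$\sigma_0=dI\wedge dz_1/z_1\wedge\dots\wedge dz_m/z_m$.
\end{itemize}
In both cases $\sigma_0$ has constant coefficients and $d=\deg I_j$. The
maximal torus $T$ of $H$ scales $z_1,\dots,z_m$ and fixes $I$. Let
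$\xi_1,\dots,\xi_m$ be the corresponding vector fields.

\subsection{The bundle of jets}

Put $r=2dm+1$. Let $G$ be the group of $r$-jets of local automorphisms of
$(V,0)$ preserving $\sigma_0$ modulo terms of order $\geq r$. It is the
semidirect product of $H$ and a unipotent group. Its Lie algebra is
$\fg^0\oplus\dots\oplus\fg^{r-1}$, where $\fg^j$ consists of the vector
fields preserving $\sigma_0$ whose coefficients are homogeneous of degree
$j+1$. As is classical, the $\fg^j$ are pairwise non-isomorphic
irreducible $H$-modules, and $[\fg^1,\fg^j]=\fg^{j+1}$.

Let $P$ be the variety of $r$-jets of charts $\psi\colon(V,0)\to X$ with
$\psi^*\sigma=\sigma_0+O(z^r)$. It is a principal $G$-bundle over the
open set where $\sigma$ is non-degenerate, and $f$ acts on it. It is
locally trivial in the Zariski topology, since $H$ and unipotent groups
are special.

\begin{prop}\label{prop:frame}
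If $x\in X(\CC)$ has a dense orbit, then every point of $P$ over $x$ has
a dense orbit in $P$.
\end{prop}

\begin{proof}
We may replace $f$ with a power. The orbit closure is invariant and meets
the generic fiber of $P\to X$. Since $\CC(X)^f=\CC$, the Picard--Vessiot
theory \cite[Theorem 1.13]{vPS} shows that a minimal non-empty invariant
closed subset of the generic fiber is a torsor under a closed subgroup
$G'\subset G$. It suffices to prove $G'=G$.

\emph{Step}~1. \emph{The map $G'\to H$ is surjective.}
Otherwise, by Chevalley's theorem, the image stabilizes a line in a
non-trivial irreducible $H$-module, which is a summand of some
$(V^*)^{\otimes N}$. The torsor then defines an invariant saturated line
bundle $\mathcal L\subset(\Omega_X^1)^{\otimes N}$ whose general fiber is
not $H$-stable. As $K_X$ is pseudo-effective, every torsion free quotient
of $(\Omega_X^1)^{\otimes N}$ has pseudo-effective determinant \cite{CP}.
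So $cK_X-\mathcal L$ is pseudo-effective for some $c$. Applying
Corollary~\ref{cor:rigid} to this class and to $K_X$, we see that
$\mathcal L$ is numerically a rational combination of periodic prime
divisors. Since $\OH^1(X,\SO_X)=0$, a power of $\mathcal L$ has a
rational section $s\neq0$ with periodic divisor.

The tensor $s$ is an eigenvector of a power of $f$. Its polar divisor on
the model $Y$ is therefore periodic, hence zero. By
Fact~\ref{fact:CY}~(3), the values of $s$ are fixed by $H$. This is a
contradiction.

\emph{Step}~2. By the conjugacy of Levi subgroups, we may assume
$H\subset G'$. Then $\operatorname{Lie}G'$ is the sum of some of the
$\fg^j$. If it contains $\fg^1$, then $G'=G$. If not, the $2$-jets of the
elements of $G'$ are linear, and the torsor defines an invariant rational
affine connection for which $\sigma$ is parallel. Its polar divisor on
$Y$ is zero, as before. By Fact~\ref{fact:CY}~(3), its curvature at any
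point is an $H$-equivariant map $\bigwedge^2V\to\fg^0$. Such a map
vanishes, because $\fg^0$ is irreducible and of larger dimension. This
contradicts Fact~\ref{fact:CY}~(4).
\end{proof}

Note that a very general point of $X(\CC)$ has a dense orbit, by
Corollary~\ref{cor:rigid}~(3) and \cite[Th\'eor\`eme 4.1]{AC}.

\subsection{Twist points}

A $T$-invariant formal vector field preserving $\sigma_0$ has the form
$\sum b_j(I)\xi_j$. Here $b_j=\partial h/\partial I_j$ for a function
$h(I)$ in type $\Sp$, and the $b_j$ are arbitrary in type $\SL$. So the
centralizer of $T$ in $G$ consists of the jets
\begin{equation}\label{eq:normal}
t\cdot\exp\Bigl(\sum\nolimits_j b_j(I)\xi_j\Bigr),
\qquad t\in T,\quad b_j(0)=0.
\end{equation}

\begin{dfn}
The jet \eqref{eq:normal} is a \emph{twist} if the truncations of
$b_1,\dots,b_m$ to degree $\leq m$ in $I$ are linearly independent. A
\emph{twist point} is a fixed point $o\in X(\kk)$ of some $f^k$, $k>0$,
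such that the $r$-jet of $f^k$ is a twist in some chart belonging to
$P_o$.
\end{dfn}

The twists form a non-empty open subset of the centralizer: take
$b_j=I_j$ in type $\Sp$ and $b_j=I^j$ in type $\SL$. The centralizer is a
Cartan subgroup, so its conjugates are dense in $G$. Hence there is a
closed subset $\SV\subsetneq G$ outside which every element is conjugate
to a twist.

Let $\lambda=\lambda_s$ be the largest dynamical degree of $f$, and
$\Pi_k$ the set of isolated fixed points of $f^k$.

\begin{fact}\label{fact:count}
There exist $c>0$ and $k_0\geq1$ such that $\sharp\Pi_k\geq c\lambda^k$
for all large multiples $k$ of $k_0$.

Indeed, a $C^\infty$ diffeomorphism of a compact manifold has an ergodic
measure of maximal entropy \cite{Ne}. For $f$ on $X(\CC)$, this entropy
is $\log\lambda$ \cite{Gr}, \cite{Yo}. An ergodic measure of entropy
greater than $\log\lambda_{s-1}$ and $\log\lambda_{s+1}$ has no zero
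Lyapunov exponent \cite{dT}. Finally, a smooth diffeomorphism with a
hyperbolic measure of maximal entropy $\log\lambda$ has at least
$c\lambda^k$ hyperbolic points of period $k$, for $k$ as above \cite{BO}.
(The points counted there are coded by periodic sequences of a Markov
shift, and are therefore hyperbolic; cf.\ \cite[\S1]{Bu}.)
\end{fact}

\begin{prop}\label{prop:twist}
Every block has a twist point.
\end{prop}

\begin{proof}
\emph{Step}~1. \emph{Setting.}
Fix a rational section $\tau$ of $P$, and define $M_k\colon X\ratmap G$
for $k\in\ZZ$ by $f^k(\tau(x))=\tau(f^kx)M_k(x)$. We regard $G$ as a
closed group of matrices through its action on the dual of the space of
$r$-jets of functions. The associated vector bundle extends to all of $X$
together with the action of $f$, and $\tau$ gives a rational frame of it.

Choose a very ample effective divisor $D$ which bounds the poles of this
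frame and of its dual, and outside which $\tau$ is regular. We also
require that $|D-K_X|\neq\emptyset$ and that $\Omega^1_X$ embeds in
$\SO(D)^{\oplus n}$. Put $D_i=(f^i)^*D$ and $N_k=D+D_k$. Then the entries
of $M_k$ and $M_k^{-1}$ have poles bounded by $N_k$.

Write $\preceq$ for the pseudo-effective order. There exist $B$ and $C_0$
with $D\preceq f^*B-B$ and $\pm B\preceq C_0D$. Summing the pullbacks,
\begin{equation}\label{eq:tele}
D_a+D_{a+1}+\dots+D_{b-1}\preceq C_0(D_a+D_b)\qquad(a<b).
\end{equation}
By Lemma~\ref{lem:growth}, there is $C_1$ with $N_k^n\leq C_1\lambda^k$
for $k\geq0$.

The fixed locus of $f^k$ is the base locus of a linear subsystem of
$|N_k|$. Hence, for any effective divisor $R$,
\begin{equation}\label{eq:bezout}
\sum\nolimits_{x\in\Pi_k}\operatorname{mult}_xR\leq R\cdot N_k^{n-1}.
\end{equation}
To see this, cut $R$ successively by general members, each time first
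discarding the components contained in the base locus; these components
miss $\Pi_k$. Since $\Pi_k$ is invariant, the sets $\Pi_k\cap D_i$ have
the same cardinality for all $i$. Summing \eqref{eq:bezout} for
$R=D_0,\dots,D_{k-1}$, we obtain
\begin{equation}\label{eq:few}
\sharp(\Pi_k\cap D_i)\leq C_0C_1\lambda^k/k .
\end{equation}

Assume that there is no twist point. Then $M_k(x)\in\SV$ for all
$x\in\Pi_k\setminus D$. Fix an integer $\mu>2(n+3)C_1/c$.

\emph{Step}~2. \emph{Auxiliary functions.}
Let $R_e$ be the space of functions on $G$ given by polynomials of degree
$\leq e$ in the matrix entries, and $\mathcal I$ the ideal of $\SV$. As
$\dim\SV<\dim G$, a comparison of Hilbert functions gives
\begin{equation}\label{eq:hilb}
\dim R_e/(R_e\cap\mathcal I^\mu)=o(\dim R_e)\qquad(e\to\infty).
\end{equation}
For $e,i\geq1$, put $Q_\pm=D+eD_{\pm i}$. The $n$-th difference of the
polynomial $j\mapsto h^0(K_X+jQ_\pm)$, $j\geq1$, equals $Q_\pm^n$. So one
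of its values for $1\leq j\leq n+1$ is at least $2^{-n}Q_\pm^n$, and
$h^0((n+2)Q_\pm)\geq2^{-n}Q_\pm^n$. We view an element
\[ \widetilde F\in\OH^0((n+2)Q_+)\otimes\OH^0((n+2)Q_-)\otimes R_e \]
as a rational function on $X\times X\times G$, and put
\[ F(x,y,g)=\widetilde F\bigl(x,y,M_{-i}(y)\,g\,M_i(x)^{-1}\bigr). \]
Choose a basis $\{\psi_\nu\}$ of $R_e$ containing a basis of
$R_e\cap\mathcal I^\mu$, and write $F=\sum F_\nu(x,y)\psi_\nu(g)$. Then
$F_\nu$ is a section of $Q'_+\boxtimes Q'_-$, where
$Q'_\pm=(n+2)Q_\pm+e(D+D_{\pm i})$.

We require $F_\nu$ to vanish to order $\mu$ along the diagonal whenever
$\psi_\nu\notin\mathcal I^\mu$. For each such $\nu$, the number of linear
conditions is at most
\begin{align*}
\sum\nolimits_{j<\mu}
h^0\bigl(\operatorname{Sym}^j\Omega_X^1\otimes\SO(Q'_++Q'_-)\bigr)
&\leq C\,e^n(D+D_i+D_{-i})^n\\
&\leq C'(eD_i+eD_{-i})^n\leq C''(Q_+^n)(Q_-^n),
\end{align*}
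with constants independent of $e$ and $i$. The first inequality follows
from $h^0(Q)\leq Q^n+n$ for very ample $Q$. The second follows from
$D\preceq C_0(D_i+D_{-i})$. The third follows from the reverse
Khovanskii--Teissier inequality (see \cite{JL}): for nef classes $\alpha$
and $\beta$,
\[ (D^n)(\alpha^j\beta^{n-j})\leq\tbinom nj
(\alpha^jD^{n-j})(D^j\beta^{n-j}). \]
The number of unknowns is at least $4^{-n}(Q_+^n)(Q_-^n)\dim R_e$. By
\eqref{eq:hilb}, we can therefore fix $e$ such that a non-zero solution
$F=F^{(i)}$ exists for \emph{every} $i\geq1$.

\emph{Step}~3. \emph{Vanishing along the graphs.}
Fix an integer $l\geq2(n+3)C_0e$, and let $k$ be a large multiple of
$k_0$. By \eqref{eq:tele}, some $1\leq i\leq l$ satisfies
\[ (D_i+D_{k-i})\cdot N_k^{n-1}\leq2C_0N_k^n/l. \]
Consider the rational function
\[ \phi(x)=F^{(i)}\bigl(x,f^kx,M_k(x)\bigr)
=\widetilde F\bigl(x,f^kx,M_{k-2i}(f^ix)\bigr). \]
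By the second expression, its poles are bounded by
$(n+2)N_k+(n+3)e(D_i+D_{k-i})$. By the first, it vanishes to order $\mu$
at each point of $\Pi_k$ outside $D\cup D_i\cup D_{-i}$, since one of the
two factors of every term $F_\nu\psi_\nu$ does. There are at least
$c\lambda^k/2$ such points, by Fact~\ref{fact:count} and \eqref{eq:few}.
If $\phi\neq0$, then \eqref{eq:bezout} gives
\[ \mu c\lambda^k/2\leq(n+3)N_k^n\leq(n+3)C_1\lambda^k, \]
contrary to the choice of $\mu$.

Thus the non-zero function $F^{(1)}\cdots F^{(l)}$ vanishes at
$(x,f^kx,M_k(x))$ for very general $x\in X(\CC)$ and all large multiples
$k$ of $k_0$. But the points $(f^kx,M_k(x))$ are the iterates of
$\tau(x)$, so they are dense in $X\times G$ by
Proposition~\ref{prop:frame}. This is a contradiction.
\end{proof}

\section{Invariant tori and $p$-adic periods}\label{sect:tori}

Let $p$ be an odd prime, and normalize $\val(p)=1$ and $|p|=1/p$. Over
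$\CC_p$ we use dagger spaces, that is, rigid spaces with overconvergent
functions. Let $\TT=\{|\theta_1|=\dots=|\theta_m|=1\}$ be the dagger
torus, and $\BS=\{|t|=1\}$ the one-dimensional one. The \emph{residue} of
a $1$-form on $\BS$ is the coefficient of $dt/t$ in its Laurent
expansion.

\begin{lem}\label{lem:fourier}
For $\xi\in\CC_p^m$, let $\TT_\xi\subset\TT$ be the subtorus defined by
$\theta^\nu=1$ for all $\nu\in\ZZ^m$ with $\nu\cdot\xi=0$. A function on
$\TT$ which vanishes at $e^{j\xi}$ for all sufficiently divisible
positive integers $j$ vanishes on $\TT_\xi$.
\end{lem}

\begin{proof}
Write the function as $\sum c_\nu\theta^\nu$, where $c_\nu\to0$.
Expanding in $j$, we find that $\sum c_\nu\phi(\nu\cdot\xi)=0$ for every
polynomial $\phi$. Polynomials are dense in the continuous functions on
the compact set $\ZZ_p^m\cdot\xi$, by Kaplansky's theorem. So we may take
for $\phi$ the characteristic function of a ball. Shrinking the ball to a
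point $b$, we get $\sum_{\nu\cdot\xi=b}c_\nu=0$ for every $b$. This is
the assertion.
\end{proof}

\subsection{Construction of the tori}

Let $o$ be a twist point of a block $X$. Suppose given an embedding
$\kk\subset\overline{\QQ}_p$ for which the multipliers at $o$ are units.
Such embeddings exist for infinitely many $p$, even for finitely many
blocks at once, by \cite{Ca}.

\begin{prop}\label{prop:KAM}
After replacing $f$ with a power, the following holds. Let $L/\QQ_p$ be a
finite extension, $\Lambda\subset\QQ$ a finite union of cosets of $\ZZ$,
and $W\subsetneq X$ a closed subset. Then there exist a closed polydisc
$U\subset X_{\CC_p}$, an immersion $\iota\colon\TT\to U$, and
$a\in\overline{\QQ}_p^{\,m}$ with $|a_j|\leq p^{-2}$, such that\emph{:}
\begin{enumerate}
\item $\iota(1)\in X(\kk)\setminus W$ and
$f(\iota(\theta))=\iota(e^a\theta)$.
\item $\nu\cdot a\notin L$ for every non-zero $\nu\in\ZZ^m$.
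\item In type $\Sp$, the form $\sigma=d\alpha$ is symplectic on $U$ and
$\iota^*\sigma=0$. For every non-zero $\nu\in\ZZ^m$, the residue of
$\alpha$ along $t\mapsto\iota(t^{\nu_1},\dots,t^{\nu_m})$ is non-zero,
and its valuation is not in $\Lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step}~1. \emph{Passing to a vector field.}
Moser's argument, which is valid for $p$-adically convergent power
series, extends the given $r$-jet of a chart at $o$ to a chart in which
$\sigma=\sigma_0$. We enlarge $L$ so that $f$ and the chart are defined
over $L$. Replace $f$ with a power which fixes $o$ and whose linear part
is congruent to $1$ modulo $p^2$. On a small polydisc $U$ we then have
$\|f^*-1\|\leq p^{-2}$. So $v=\log f^*$ is a vector field preserving
$\sigma$, and $f^*=\exp v$ (cf.\ \cite{Po}). Taking the logarithm of
\eqref{eq:normal}, we get
\[ v=\sum\nolimits_j a_j(I)\xi_j+R, \]
where the coefficients of $R$ are $O(z^{r+1})$. The $a_j$ are polynomials
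over $L$ whose non-constant parts of degree $\leq m$ are linearly
independent.

\emph{Step}~2. \emph{Small divisors.}
For each variable $I_j$, choose $c_j\in\overline{\QQ}_p$ of valuation
$1/\ell_j$, where the $\ell_j$ are distinct large primes. Then
$\val(c_j)\notin\Lambda$, and the monomials of degree $\leq m$ in the
$c_j$ have distinct valuations modulo $\val(L^\times)$. Let $\varpi$ be a
high power of $p$, and $\varepsilon=|\varpi|$. We introduce coordinates
$(\theta,J)$ by
\[ z_j=\varpi\theta_j\quad(j\leq m),\qquad I_j=\varpi^dc_j(1+pJ_j). \]
For $0\leq h\leq2$, let $\Delta_h\subset U$ be the affinoid
$\{p^{-h}\leq|\theta_j|\leq p^h,\ |J_j|\leq1\}$. We define the norm of a
vector field on $\Delta_h$ as the largest supremum norm of its
coefficients in the frame $\xi_j=\theta_j\partial/\partial\theta_j$,
$\partial/\partial J_j$. Then $\|[u,u']\|\leq\|u\|\,\|u'\|$. All the
$|z_j|$ are comparable to $\varepsilon$ on $\Delta_2$, so
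$\|R\|=O(\varepsilon^r)$.

For $\nu\in\ZZ^m$, put $|\nu|_p=\max|\nu_j|$, and let $|\nu|_1$ be the
sum of the ordinary absolute values. We claim that, for small
$\varepsilon$,
\begin{equation}\label{eq:dio}
|\nu\cdot a-b|\geq\gamma|\nu|_p\quad\text{on }\Delta_2,
\qquad\text{for all }\nu\in\ZZ^m,\ b\in L,
\end{equation}
where $\gamma=\gamma_0\varepsilon^{dm}<1$ and $\gamma_0>0$ is a constant.
Indeed, the non-zero terms of degree $\leq m$ of the polynomial
$\nu\cdot a(I)-b$ have distinct absolute values, so they cannot cancel.
By the linear independence, one of them has absolute value at least
$\gamma_0\varepsilon^{dm}|\nu|_p$. The remaining terms are
$O(\varepsilon^{d(m+1)}|\nu|_p)$.

\emph{Step}~3. \emph{A space of vector fields.}
Every vector field on $\Delta_h$ is a convergent sum $u=\sum u^{(\nu)}$
of its components of weight $\nu\in\ZZ^m$ for the torus. Let $\fe$ be the
closed space of the fields $u$ preserving $\sigma$ such that $u^{(0)}$
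has the form $\sum b_j(J)\xi_j$. We have $R\in\fe$, since $R$ is defined
on $U$.

If $u$ and $u'$ preserve $\sigma$, then $[u,u']\in\fe$. In fact, the form
$i_{[u,u']}\sigma=d(i_ui_{u'}\sigma)$ is exact. So its component of
weight zero lies in the ideal generated by the $dJ_j$. By the formula for
$\sigma_0$, this means that $[u,u']^{(0)}$ involves no
$\partial/\partial J_j$.

\emph{Step}~4. \emph{One step of the iteration.}
Suppose that $v=S+R$ on $\Delta_h$, where $S=\sum a_j(J)\xi_j$ and $R$
belong to $\fe$, $\|S\|\leq1$, and \eqref{eq:dio} holds. Put
$\eta=\|R\|$. On the fields of weight $\nu\neq0$, the operator $\ad S$ is
the sum of the multiplication by $\nu\cdot a$ and the operator
\[ \theta^\nu\xi_j\mapsto0,\qquad
\theta^\nu\frac{\partial}{\partial J_j}\mapsto
-\theta^\nu\sum\nolimits_i\frac{\partial a_i}{\partial J_j}\xi_i . \]
The latter is linear over the functions of $J$, has square zero, and has
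norm $\leq1$. Since $|\nu|_p\geq1/|\nu|_1$, the operator $\ad S$ has an
inverse of norm $\leq|\nu|_1^2/\gamma^2$ in weight $\nu$. Note that
$x^2p^{-\delta x}\leq\delta^{-2}$ for $x,\delta>0$. Hence the equation
$[S,u]=R-R^{(0)}$ has a solution on $\Delta_{h-\delta}$ with
\[ u^{(0)}=0,\qquad\|u\|\leq\eta/(\gamma\delta)^2. \]
For the Lie derivatives, we have
$\mathcal L_S\mathcal L_u\sigma=\mathcal L_{[S,u]}\sigma=0$. On the forms
of weight $\nu\neq0$, the operator $\mathcal L_S$ is again the sum of
$\nu\cdot a$ and a nilpotent operator, so it is injective. Thus $u$
preserves $\sigma$.

If $\|u\|\leq1/p$, then $\exp u$ is an automorphism of
$\Delta_{h-\delta}$ preserving $\sigma$. It transforms $v$ into
\[ \exp(\ad u)v=(S+R^{(0)})+R',\qquad
R'=\sum_{j\geq1}\frac{(\ad u)^jR}{j!}
+\sum_{j\geq2}\frac{(\ad u)^{j-1}(R^{(0)}-R)}{j!}. \]
Here $R'\in\fe$ by \emph{Step}~3. As $|j!|\geq p^{-(j-1)/2}$, we have
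$\|R'\|\leq p\eta^2/(\gamma\delta)^2$. If $\eta<\gamma$, then $S+R^{(0)}$
satisfies \eqref{eq:dio} with the same $\gamma$.

\emph{Step}~5. \emph{Conclusion.}
We iterate \emph{Step}~4 from $h=2$, with $\delta_k=2^{-k-1}$ for
$k\geq0$. The numbers $s_k=4^{k+2}p\,\eta_k/\gamma^2$ satisfy
$s_{k+1}\leq s_k^2$, and $\|u_k\|\leq s_k/p$. Moreover
$s_0=O(\varepsilon^{r-2dm})=O(\varepsilon)$. So, for small $\varepsilon$,
all the steps are allowed. The composites of the automorphisms converge
to an automorphism $\Phi$ of $\Delta_1$, defined over a finite extension
of $L$. It preserves $\sigma$, satisfies $\|\Phi^*-1\|=O(\varepsilon)$,
and pulls $v$ back to a field $\sum a_j^\infty(J)\xi_j$ for which
\eqref{eq:dio} holds.

Since $\kk$ is dense in $\overline{\QQ}_p$, there is a point
$\Phi(\theta^*,J^*)\in X(\kk)\setminus W$ with
$(\theta^*,J^*)\in\Delta_0$. Put $\iota(\theta)=\Phi(\theta\theta^*,J^*)$
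and $a=a^\infty(J^*)$. Then (1) and (2) hold.

In type $\Sp$, take $\alpha=\sum z_{m+j}dz_j=\sum I_j\,d\theta_j/\theta_j$.
We have $\iota^*\sigma=0$, so $\iota^*\alpha$ is the sum of an exact form
and $\sum\rho_j\,d\theta_j/\theta_j$ for constants $\rho_j$. Since
$\|\Phi^*\alpha-\alpha\|=O(\varepsilon^3)$, we have
$\val(\rho_j)=\val(\varpi^2c_j)$. These valuations are distinct modulo
$\ZZ$ and lie outside $\Lambda$. The residue in (3) is $\sum\nu_j\rho_j$,
so (3) follows.
\end{proof}

\subsection{Periods}

Let $K_0$ be the maximal unramified extension of $\QQ_p$.

\begin{fact}[Colmez--Nizio\l{} {\cite[Theorem 1.3 and \S4]{CN}}]
\label{fact:HK}
On smooth dagger varieties over $\CC_p$, there is a functor
$\mathrm R\Gamma_\HK$ to complexes of $K_0$-vector spaces, with a natural
quasi-isomorphism
$\mathrm R\Gamma_\HK\mathbin{\widehat\otimes}_{K_0}\CC_p
\simeq\mathrm R\Gamma_\dR$. Both are functorial in the derived
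$\infty$-category. For an affinoid or a proper variety, the cohomology is
finite-dimensional and $\OH^i_\dR=\OH^i_\HK\otimes_{K_0}\CC_p$.
\end{fact}

\begin{prop}\label{prop:period}
Let $\sigma$ be a $2$-form on a smooth projective variety $X$ over
$\CC_p$. There is a finite union $\Lambda\subset\QQ$ of cosets of $\ZZ$
with the following property. Suppose given a commutative diagram
\[ \begin{CD}
\BS' @>>> \BS @>>> U\\
@VVV @. @VVV\\
F @= F @>>> X
\end{CD} \]
in which $U$ is a closed polydisc, $\BS'\to\BS$ is a finite \'etale
covering, and $F$ is a smooth projective variety with $\OH^1_\dR(F)=0$ on
which $\sigma$ pulls back to zero. Write $\sigma=d\alpha$ on $U$. Then
the residue of $\alpha$ along $\BS$ is zero or has valuation in
$\Lambda$.
\end{prop}

\begin{proof}
Write $[\sigma]=\sum_{j\geq1}b_je_j$ with $e_j\in\OH^2_\HK(X)$ and with
$b_j\in\CC_p$ linearly independent over $K_0$. The space $\OH^1_\dR(\BS)$
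is spanned by $[dt/t]$, so $[dt/t]=b_0e_0$ for some $b_0\in\CC_p^\times$
and $e_0\in\OH^1_\HK(\BS)$. Let $\Lambda$ be the set of valuations of the
non-zero elements of $b_0^{-1}\sum_{j\geq1}K_0b_j$. Elements whose
valuations are distinct modulo $\ZZ$ are linearly independent over $K_0$.
So $\Lambda$ is a finite union of cosets.

In either cohomology theory, the diagram gives a map from
$\mathrm R\Gamma(X)$ to the mapping fiber of
$\mathrm R\Gamma(F)\oplus\mathrm R\Gamma(U)\to\mathrm R\Gamma(\BS')$. As
$\OH^1(F)$, $\OH^1(U)$, and $\OH^2(U)$ vanish, we obtain a map
\[ \partial\colon\operatorname{Ker}\bigl(\OH^2(X)\to\OH^2(F)\bigr)
\to\OH^1(\BS') \]
compatible with the comparison of Fact~\ref{fact:HK}. Each $e_j$,
$j\geq1$, lies in the kernel, by the independence of the $b_j$. In de
Rham cohomology, $\partial[\sigma]=\pm[\alpha]=\pm\rho\,[dt/t]$, where
$\rho$ is the residue. Hence
\[ \pm\rho\,b_0\,e_0|_{\BS'}=\sum\nolimits_{j\geq1}b_j\,\partial e_j. \]
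The class $e_0|_{\BS'}$ is non-zero, by the trace map for differential
forms. Applying a $K_0$-linear form on $\OH^1_\HK(\BS')$ which takes the
value $1$ on it, we get $\rho b_0\in\sum K_0b_j$.
\end{proof}

\section{Dense orbits}\label{sect:proof}

\subsection{The case of a block}

Let $X$ be a block of dimension $n$, and let $f$ be replaced with a power
as in Proposition~\ref{prop:KAM}. We choose the data there as follows.
\begin{itemize}
\item $L$ contains all the extensions of $\QQ_p$ of degree $\leq2n$.
\item In type $\Sp$, $\Lambda$ is given by Proposition~\ref{prop:period}.
\item $W$ contains the periodic prime divisors, and an effective
$\RR$-divisor $E$ such that $f^*B-B-E$ is ample for some $B$.
\end{itemize}

\begin{prop}\label{prop:block}
With these choices, $x=\iota(1)$ has a dense orbit.
\end{prop}

\begin{proof}
Let $Z$ be the Zariski closure of $\iota(\TT)$; it is irreducible. By
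Lemma~\ref{lem:fourier} and Proposition~\ref{prop:KAM}~(2), every point
of $\iota(\TT)$ has a dense orbit in $Z$. In particular, $Z$ is defined
over $\kk$, and $\iota(\TT)$ avoids all proper periodic closed subsets of
$Z$, such as the singular locus. In type $\SL$, we have $\dim Z\geq n-1$
and $Z\not\subset W$, so $Z=X$. We now assume that $X$ is of type $\Sp$
and $Z\neq X$, and derive a contradiction.

\emph{Step}~1. \emph{A null vector field.}
The tangent space of the torus at $x$ is Lagrangian and is contained in
$T_xZ$. So it contains the symplectic orthogonal $(T_xZ)^\perp\neq0$.
Extend a non-zero vector of $(T_xZ)^\perp$ to a translation-invariant
vector field $\xi$ on $\TT$. It lies in the kernel of $\sigma|_Z$ along
the orbit of $x$, hence along the whole torus by Lemma~\ref{lem:fourier}.

\emph{Step}~2. \emph{A fibration.}
Since $Z\not\subset E$, the restriction $f|_Z$ is hyperbolic. The base of
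the maximal rationally connected fibration of a resolution of $Z$ is not
uniruled \cite{GHS}. We apply Remark~\ref{rem:models} and
Proposition~\ref{prop:split} to this base, which may be a point. Passing
to a power of $f$ only multiplies $a$ by an integer. So we may assume
that there are equivariant surjective morphisms
\[ Z\longleftarrow Z^+\xrightarrow{\ \psi\ }A\times\prod\nolimits_iX_i, \]
where $Z^+$ is smooth and generically finite over $Z$, the $X_i$ are
blocks, and a general fiber of $\psi$ is rationally connected. The
pullback of $\sigma$ to $Z^+$ descends along $\psi$. It therefore equals
\[ \psi^*\Bigl(\sigma_A+\sum\nolimits_{i\in S}c_i\sigma_i\Bigr), \]
where $\sigma_A$ is a $2$-form on $A$, $S$ is a set of indices of blocks
of type $\Sp$, and $c_i\neq0$. Let
$\pi\colon Z^+\to A\times\prod_{i\in S}X_i$ be the induced morphism. A
general fiber of $\pi$ has a rationally connected fibration over a
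product of blocks. Hence every smooth fiber $F$ of $\pi$ has
$\OH^1_\dR(F)=0$. Moreover, $\sigma$ pulls back to zero on $F$.

Put $\TT^+=\TT\times_ZZ^+$. This is finite \'etale over $\TT$, since
$Z^+\to Z$ is so over an invariant open set. The map $f$ and the
invariant vector fields lift to $\TT^+$. All the points of $\TT^+$ have
dense orbits in $Z^+$. So $\psi$ is smooth at these points, the
$\sigma_i$ are non-degenerate at their images, and the fibers of $\pi$
through them are smooth.

\emph{Step}~3. \emph{The $1$-forms of $A$ vanish on $\TT^+$.}
Otherwise, their pullbacks include a non-zero eigenform. Its eigenvalue
$\beta$ is an eigenvalue of $f^*$ on $\OH^1(A(\CC),\QQ)$. So $\beta$ is
algebraic of degree $\leq2n$, and it is not a root of unity because $f$
is hyperbolic on $A$. Contracting the form with a suitable invariant
vector field, we get a non-zero function on $\TT^+$ with eigenvalue
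$\beta$. Some non-leading coefficient of its characteristic polynomial
over $\SO(\TT)$ is non-zero. This is an eigenfunction on $\TT$ with
eigenvalue $\beta^j$ for some $j\geq1$. Its Laurent expansion shows that
$\beta^j=e^{\nu\cdot a}$ for some $\nu\in\ZZ^m$. Then
$\nu\cdot a=\log\beta^j\in L$. Hence $\nu=0$ and $\beta^j=1$, which is a
contradiction.

\emph{Step}~4. \emph{A circle in a fiber.}
By \emph{Steps}~1 and 2, the image of $\xi$ in $X_i$ is zero for
$i\in S$. By \emph{Step}~3, its image in $A$ is zero. So $d\pi(\xi)=0$ on
$\TT^+$. Let $F$ be the fiber of $\pi$ through a point of $\TT^+$ over
$1\in\TT$. It contains the integral curve of $\xi$ through this point.
Thus the image of $F$ in $Z$ contains $\iota(e^{j\xi})$ for all
$p$-adically small $j$. By Lemma~\ref{lem:fourier}, it contains
$\iota(\TT_\xi)$.

As $\xi\neq0$, there is a non-trivial cocharacter $\BS\to\TT_\xi$. The
smooth curve $\BS\times_\TT\TT^+$ is finite \'etale over $\BS$, and
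infinitely many of its points are mapped into $F$. So one of its
connected components $\BS'$ is mapped into $F$. Now
Proposition~\ref{prop:period} contradicts
Proposition~\ref{prop:KAM}~(3).
\end{proof}

\subsection{Proof of Theorem B}

To pass from blocks to products, we need the following.

\begin{lem}\label{lem:lift}
Let $Z$ be a projective variety with a hyperbolic automorphism, and
$Z\to X$ an equivariant surjective morphism to a block. Then it has no
equivariant rational lift to the Grassmann bundle $\Gr(j,T_X)$ for
$0<j<\dim X$.
\end{lem}

\begin{proof}
Let $\Sigma$ be the closure of the image of such a lift. By
Fact~\ref{fact:xie}, $f$ is hyperbolic on $\Sigma$. Suppose that a
general fiber $F$ of $\Sigma\to X$ has dimension $e>0$. The Pl\"ucker
class $h$ is invariant and relatively ample. So
$D\mapsto D\cdot h^{e-1}\cdot F$ is an invariant linear form which is
positive on big classes. This contradicts Fact~\ref{fact:xie}.

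Hence $\Sigma\to X$ is generically finite, and its fiber over a point
$x\in X(\CC)$ with dense orbit is finite. For a subspace $V'\subset V$,
the points of $P$ whose linear part sends $V'$ to a point of $\Sigma$
form an invariant closed subset. By Proposition~\ref{prop:frame}, this
subset is all of $P$ as soon as it meets $P_x$. So the finite non-empty
fiber $\Sigma_x$ is stable under $H$. This is impossible, since $H$ is
connected and $V$ is irreducible.
\end{proof}

By Proposition~\ref{prop:split}, it suffices to prove Theorem~B for
$A\times Y$, where $Y=X_1\times\dots\times X_t$ is a product of blocks.

\emph{Step}~1. \emph{A dense orbit on $Y$.}
Choose a twist point of each block by Proposition~\ref{prop:twist}, and
an embedding $\kk\subset\overline{\QQ}_p$ and a power of $f$ suitable for
all of them. We apply Proposition~\ref{prop:block} to $X_1,\dots,X_t$ in
turn, each time taking a field $L$ which contains the coordinates of the
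vectors $a$ found before. We obtain points $x_i\in X_i(\kk)$ with dense
orbits, lying on tori whose frequencies are jointly linearly independent
over $\ZZ$.

Let $Z$ be the orbit closure of $y=(x_1,\dots,x_t)$. By
Lemma~\ref{lem:fourier}, it is the Zariski closure of the product of the
tori. So $Z$ is irreducible, and $T_yZ\cap T_{x_i}X_i\neq0$ for every
$i$. Since the orbit of $y$ is dense in $Z$, this intersection has the
same dimension as at a general point of $Z$. As $Z$ dominates every
factor, $f|_Z$ is hyperbolic: take the sum of the pullbacks of the
classes $B$. Lemma~\ref{lem:lift} now shows that $T_yZ$ contains
$T_{x_i}X_i$ for every $i$. Thus $Z=Y$.

\emph{Step}~2. \emph{The abelian factor.}
By Corollary~\ref{cor:rigid}~(3) and the theorem of Ghioca--Scanlon
\cite{GS}, some $b\in A(\kk)$ has a dense orbit. Let $Z$ be the orbit
closure of $(b,y)$. Passing to a power of $f$, we may assume that $Z$ is
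irreducible. It dominates both $A$ and $Y$, so $f|_Z$ is hyperbolic.

Suppose that $Z\neq A\times Y$. Since $Z$ dominates $Y$, its conormal
space at a general point projects injectively to $\OH^0(A,\Omega_A^1)$.
This defines an equivariant rational map from $Z$ to a Grassmann variety,
which is constant by Corollary~\ref{cor:rigid}~(3). The corresponding
subspace is invariant, so it contains a non-zero eigenform $\eta$. There
is a unique rational section $\zeta$ of $\Omega^1_Y|_Z$ such that
$(\eta,\zeta)$ is conormal to $Z$. By the uniqueness, $\zeta$ is an
eigenvector of $f^*$. It is non-zero, since $Z$ dominates $A$. The kernel
of a non-zero component of $\zeta$ is an invariant field of hyperplanes
in some $T_{X_i}|_Z$. This contradicts Lemma~\ref{lem:lift}, and
Theorem~B is proved. \hfill\qedsymbol

\subsection{Proofs of Theorems A and C}

Let $f$ be a surjective endomorphism of a hyperk\"ahler manifold $X$. It
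is \'etale because $K_X\sim0$, and hence an automorphism. If
$\lambda_1>1$, then $f$ is hyperbolic by Oguiso's formula \cite{Og1}, and
Theorem~B applies.

Suppose that $\lambda_1=1$. If $f^*$ has finite order on the
N\'eron--Severi group, then $f$ has finite order, since $X$ has no vector
field; so (a) holds. Otherwise $f^*$ is a parabolic isometry for the
Beauville--Bogomolov form, and fixes a non-trivial nef line bundle. Every
nef line bundle on $X$ is semiample \cite[Theorem 1.1]{EM}. Hence some
multiple of this one contains an invariant pencil. Its Stein
factorization is an equivariant rational fibration over a curve, and the
curve is $\PP^1$ because $X$ is simply connected. By
\cite[Proposition 2.3]{NZ}, a dominant rational self-map of a projective
manifold of non-negative Kodaira dimension can induce only an
automorphism of finite order on the base of a fibration over $\PP^1$. So
(a) holds again. This proves Theorem~A.

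For Theorem~C, let $K'$ be a number field over which the automorphism and
a point with dense orbit are defined. The orbit is contained in $X(K')$.
\hfill\qedsymbol

\appendix

\section{Growth of the dominant degree}\label{append:deg}

The lemma below excludes a polynomial factor in the growth of degrees.
More general results are proved by Hu--Jiang \cite{HJ}; we include a
short argument for the case that we need.

\begin{lem}\label{lem:growth}
Let $f$ be a hyperbolic automorphism of a smooth projective variety of
dimension $n\geq2$, with largest dynamical degree $\lambda=\lambda_s$.
For an ample divisor $D$ and $D_k=(f^k)^*D$, one has
$(D+D_k)^n=O(\lambda^k)$.
\end{lem}

\begin{proof}
We have $0<s<n$, since $\lambda_0=\lambda_n=1$. The numbers
$D_k^jD^{n-j}$ grow at the exponential rate $\lambda_j$. So it suffices
to bound $\delta_k=D_k^sD^{n-s}$.

Four vectors in the closed positive cone of a Lorentzian form $q$ satisfy
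\[ \Bigl|\sqrt{q(x,y)q(x',y')}-\sqrt{q(x,y')q(x',y)}\Bigr|
\leq\sqrt{q(x,x')q(y,y')}. \]
For isotropic vectors, this is Ptolemy's inequality on a sphere. The
general case is reduced to that one by adding four mutually orthogonal
negative directions. Take $x=D_k$, $x'=D_{k+1}$, $y=D$, $y'=D_{-1}$, and
put $m_{i,j}=x^{s-i}x'^{\,i}y^{n-s-j}y'^{\,j}$. For $i<s$ and $j<n-s$,
the intersection with $x^{s-1-i}x'^{\,i}y^{n-s-1-j}y'^{\,j}$ is a
Lorentzian form, by the Hodge index theorem. The classes $x$ and $x'$ are
comparable in the nef order, uniformly in $k$, and so are $y$ and $y'$.
Since $\lambda_{s-1}\lambda_{s+1}<\lambda_s^2$, the inequality gives
\[ \frac{m_{i,j}\,m_{i+1,j+1}}{m_{i+1,j}\,m_{i,j+1}}=1+O(\rho^k) \]
for some $\rho<1$. Multiplying over all $i$ and $j$, we get
$\delta_k\delta_{k+2}/\delta_{k+1}^2=1+O(\rho^k)$. Therefore
$\log\delta_{k+1}-\log\delta_k=\log\lambda+O(\rho^k)$, and
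$\delta_k/\lambda^k$ is bounded.
\end{proof}

\end{document}
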